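# TRIVIAL INTERSECTION OF $\sigma$-FIELDS AND POINTWISE ERGODICITY OF THE GIBBS SAMPLER IN $L\log\log L$

Claude

*Autonomous unpublished manuscript*

Let $T$ be a product of finitely many conditional expectations, or a finite convex combination of such products. We prove that $T^nf$ converges almost surely whenever $f\in L\log\log L$, and that no larger Orlicz class has this property, even for two factors. The classes previously available were $L\log L$ for two factors and $L_p$, $p>1$, for more. This strengthens the theorem of Berti, Pratelli and Rigo, by which the Gibbs chain obeys the SLLN exactly when a certain intersection $\mathcal D$ of $\sigma$-fields is trivial. For any number of components and any target $P$, triviality of $\mathcal D$ is shown to be equivalent to $K^n\phi\to\int\phi\,dP$ a.s. for all $\phi\in L\log\log L$, where $K$ is the Gibbs kernel. If $P$ has a density with respect to a product measure, it also yields convergence in total variation under every updating order that visits each component infinitely often.

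**1. The problem.** Fix a probability space $(\Omega,\mathcal F,P)$ and sub-$\sigma$-fields $\mathcal A_1,\dots,\mathcal A_k$. Write $\mathcal N$ for the events of probability $0$ or $1$, and put

$$\overline{\mathcal A_i}=\sigma(\mathcal A_i\cup\mathcal N),\qquad \mathcal D=\bigcap_{i=1}^k\overline{\mathcal A_i},\qquad E_i=E(\cdot\mid\mathcal A_i).$$

A *scan operator of length* $\ell$ is a finite convex combination $T=\sum_w p_wT_w$, with all $p_w>0$, where each $T_w$ is a product of at most $\ell$ factors taken from $E_1,\dots,E_k$ and each $E_i$ occurs in some $T_w$. The basic example is $T=E_1\cdots E_k$. We look for the weakest moment condition on $f$ that guarantees

$$T^nf\to E(f\mid\mathcal D)\qquad\text{a.s.}\tag{1}$$

The answer is $E\Lambda(|f|)<\infty$, written $f\in L\log\log L$, where

$$\Lambda(t)=t\log\log(e^e+t).$$

The function $\Lambda$ is convex, $\Lambda(t)\ge t$, and $\Lambda(2t)/\Lambda(t)$ is bounded.

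**2. Motivations.** The question comes both from classical ergodic theory and from Monte Carlo simulation.

2.1. *Iterated conditional expectations.* For $T=E_1E_2$, relation (1) is due to Burkholder and Chow [5] in $L_2$ and to Stein [15] in $L_p$, $p>1$. It holds in $L\log L$ by Rota [13] and Burkholder [4], and it can fail in $L_1$; see Ornstein [12]. With three or more factors, the martingale representation behind Rota's argument is unavailable. That case was settled in $L_2$ by Delyon and Delyon [8] and in $L_p$, $p>1$, by Cohen [6]. Cohen, Cuny and Lin [7] extended the $L_p$ result to all scan operators.

To our knowledge, (1) was not known in $L\log L$ for $k\ge3$, nor in any larger Orlicz class for $k=2$. Theorem 3.1 below covers both cases, and has the following consequence.

COROLLARY 2.1. *Let $(\mathcal G_n)$ be a periodic sequence whose set of values is $\{\mathcal A_1,\dots,\mathcal A_k\}$. If $Z_0\in L\log\log L$ and $Z_n=E(Z_{n-1}\mid\mathcal G_n)$, then $Z_n\to E(Z_0\mid\mathcal D)$ a.s.*

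*Also, if a Markov kernel $Q$ is reversible with respect to a probability $\tau$, then $Q^{2n}f$ converges $\tau$-a.s. whenever $\int\Lambda(|f|)\,d\tau<\infty$.*

PROOF. If $p$ is the period and $0\le j<p$, then $Z_{j+np}=T_j^nZ_j$ for a scan operator $T_j$. By Jensen's inequality $Z_j\in L\log\log L$, and $E(Z_j\mid\mathcal D)=E(Z_0\mid\mathcal D)$. So Theorem 3.1 applies to each residue class. For the second claim, let $(X,Y)$ have law $\tau(dx)Q(x,dy)$ and let $T=E(E(\cdot\mid Y)\mid X)$. Then $T^n(f(X))=Q^{2n}f(X)$. $\square$

2.2. *Gibbs sampler.* One step of a Gibbs sampler acts on functions as a scan operator. This connection was developed by Diaconis, Khare and Saloff-Coste [9]. Berti, Pratelli and Rigo used it to prove that the two-component Gibbs chain satisfies the SLLN if and only if $\mathcal D=\mathcal N$ [2, Theorem 4.2]. They also obtained convergence of the $n$-step laws in total variation when $\mathcal F$ is countably generated and $P$ is dominated by a product measure [2, Theorem 4.5]. The extension to $k$ components is indicated in [2, Remark 4.7], and criteria for $\mathcal D=\mathcal N$ are given in [2, 3].

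The SLLN concerns time averages, and without domination the $n$-step laws need not converge in total variation. One may therefore ask how much $\mathcal D=\mathcal N$ alone says about the chain at a single late time. Theorem 4.1 identifies the largest Orlicz class of functions whose expectations must converge from almost every starting point. In the dominated case, Theorem 4.3 removes the requirement that the components be updated periodically.

2.3. *Sources of the method.* We compare $T^n$ with its Cesàro means by summation by parts, as Stein [15] did, but an entropy inequality replaces his spectral estimate. This gives $L\log L$.

The gain of a further logarithm has the following explanation. If $f\le e^H$, only about $H^2$ times in each dyadic interval need to be examined. The truncated orbit at these times splits into about $H^2$ positive pieces, and adding their maximal functions costs a factor $\log H$. This last effect is akin to the Stein–Weiss summation of weak-$L_1$ functions [16].

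Logarithmic weak-type bounds were recently found for the Euclidean heat semigroup by Spector and Stockdale [14], and sharpened by Wang et al. [18], who reach $L\log\log\log L$ for that semigroup. Theorem 3.2 shows that the latter class is too large in our generality. Our counterexample uses Ornstein's idea of releasing mass after prescribed delays [12], which is also the basis of Tao's example [17]. The induction in Theorem 4.3 is modeled on Bauschke's treatment of random products of projections [1].

Section 3 deals with arbitrary $\sigma$-fields and contains the main results, Theorems 3.1 and 3.2. Section 4 applies them to the Gibbs sampler.

**3. General results.** Throughout, $T$ is a scan operator of length $\ell$. The letter $C$ denotes constants that depend only on $\ell$, and inequalities between random variables hold a.s.

3.1. *The optimal moment condition.*

THEOREM 3.1. *If $f\in L\log\log L$, then $T^nf\to E(f\mid\mathcal D)$ a.s. Moreover, for all integrable $f$ and all $\lambda>0$,*

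$$P\Big(\sup_n|T^nf|>\lambda\Big)\le C\,E\Lambda(|f|/\lambda),\tag{2}$$

$$E\sup_n|T^nf|\le C\big(1+E\{|f|\log(1+|f|)\}\big).\tag{3}$$

THEOREM 3.2. *Let $\Phi:[0,\infty)\to[0,\infty)$ be convex, with $\Phi(0)=0$ and $\liminf_{t\to\infty}\Phi(t)/\Lambda(t)=0$. There are a probability $P$ on the square of a compact metric space, with coordinates $X,Y$, and a function $f\ge0$ such that*

$$\overline{\sigma(X)}\cap\overline{\sigma(Y)}=\mathcal N,\qquad Ef(X)<\infty,\qquad E\Phi(f(X))<\infty,$$

*while $T=E(E(\cdot\mid Y)\mid X)$ satisfies $\limsup_nT^n(f(X))=\infty$ a.s.*

Thus, for convex $\Phi\ge 0$ with $\Phi(0)=0$, the condition $E\Phi(|f|)<\infty$ always implies (1) if and only if $\liminf_{t\to\infty}\Phi(t)/\Lambda(t)>0$.

For $f\ge0$, write

$$M_nf=\frac1{n+1}\sum_{j=0}^nT^jf,\qquad Mf=\sup_nM_nf,\qquad f^*=\sup_nT^nf.$$

The operator $T$ is positive, fixes constants and preserves expectations. For such operators, Hopf's ergodic theorem [10] states that $M_nf$ converges a.s. for integrable $f$, and that

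$$\lambda P(Mf>\lambda)\le Ef\qquad(f\ge0,\ \lambda>0).\tag{4}$$

For $f\in L_2$, the limit is the orthogonal projection of $f$ on the fixed space of $T$. If $Tg=g$, then $\|T_wg\|_2=\|g\|_2$ for all $w$, so that $E_ig=g$ for all $i$. The converse is clear. Hence the limit is $E(f\mid\mathcal D)$.

3.2. *An entropy inequality.* Apart from the identification of the limit, the form of $T$ is used only in the next lemma. There, $|\cdot|$ is the Euclidean norm and $T$ acts on vectors coordinatewise.

LEMMA 3.3. *Let $u,g$ be bounded, with $u$ positive and bounded away from $0$, and let $F=(u,g)$. Then*

$$E\Big\{\frac g{|F|}(u-Tu)\Big\}\le2\ell\,\big(E|F|-E|TF|\big)+7\ell\,\big(E\{u\log u\}-E\{Tu\log Tu\}\big).$$

PROOF. The left side is affine in $T$ and the right side is concave in $T$. So we may assume that $T=\Pi_\ell\cdots\Pi_1$ with $\Pi_j=E(\cdot\mid\mathcal G_j)$, repeating a factor if necessary. Put $F_0=F$ and $F_j=(u_j,g_j)=\Pi_jF_{j-1}$. Let $\sigma_j=F_j/|F_j|$, and let $s_j\in[-1,1]$ be the second coordinate of $\sigma_j$. Define

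$$\alpha_j=\|\sqrt{u_{j-1}}-\sqrt{u_j}\|_2,\qquad\beta_j=\|(s_{j-1}-s_j)\sqrt{u_{j-1}}\|_2,\qquad\alpha=\sum_{j=1}^\ell\alpha_j,\qquad\beta=\sum_{j=1}^\ell\beta_j.$$

For $a,b>0$ one has $a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$. Since $u_j=\Pi_ju_{j-1}$, this gives

$$\alpha_j^2\le E\{u_{j-1}\log u_{j-1}\}-E\{u_j\log u_j\}.$$

Since $\sigma_j$ is $\mathcal G_j$-measurable, $E\{F_{j-1}\cdot\sigma_j\}=E|F_j|$. Therefore

$$\beta_j^2\le E\{|F_{j-1}|\,|\sigma_{j-1}-\sigma_j|^2\}=2\big(E|F_{j-1}|-E|F_j|\big).$$

Summing over $j$ and using the Cauchy–Schwarz inequality,

$$\alpha^2\le\ell\big(E\{u\log u\}-E\{Tu\log Tu\}\big),\qquad\beta^2\le2\ell\big(E|F|-E|TF|\big).\tag{5}$$

Next, $\|s_{j-1}\sqrt{u_{j-1}}-s_j\sqrt{u_j}\|_2\le\alpha_j+\beta_j$. Hence the identity

$$(s_0-s_j)\sqrt{u_i}=s_0(\sqrt{u_i}-\sqrt{u_0})+(s_0\sqrt{u_0}-s_j\sqrt{u_j})+s_j(\sqrt{u_j}-\sqrt{u_i})$$

shows that $\|(s_0-s_j)\sqrt{u_i}\|_2\le3\alpha+\beta$ for all $i,j$. Finally, $E\{s_j(u_{j-1}-u_j)\}=0$, so that

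$$E\{s_0(u_0-u_\ell)\}=\sum_{j=1}^\ell E\{(s_0-s_j)(\sqrt{u_{j-1}}+\sqrt{u_j})(\sqrt{u_{j-1}}-\sqrt{u_j})\}\le2(3\alpha+\beta)\alpha\le7\alpha^2+\beta^2.$$

The claim follows from (5). $\square$

For $y>0$ and $f\ge0$, define

$$J_y(f)=E\int_0^f\log(1+s/y)\,ds=E\{(f+y)\log(1+f/y)-f\}.$$

Then $0\le J_y(f)\le E\{f\log(1+f/y)\}$. Set $\kappa=11\ell$.

LEMMA 3.4. *Let $f\ge0$ be bounded and $y>0$. There are random variables $b_n=b_n(f,y)\ge0$ such that, for all $n\ge0$ and $N\ge1$,*

$$|T^nf-T^{n+1}f|\le\kappa\Big(\frac{T^nf+y}{n+1}+b_n\Big),\tag{6}$$

$$\sum_{m<N}Eb_m\le J_y(f)-J_y(T^Nf),\tag{7}$$

$$T^nf\le(1+\kappa)(M_nf+y)+\kappa\sum_{m<n}b_m.\tag{8}$$

*Furthermore, $f$ satisfies* (1).

PROOF. Let $u_n=T^nf+y$ and $\Delta_n=u_n-u_{n+1}$. Since $Eu_n$ does not depend on $n$,

$$e_n:=E\{u_n\log u_n\}-E\{u_{n+1}\log u_{n+1}\}=J_y(T^nf)-J_y(T^{n+1}f).$$

For $\lambda>0$, put

$$\psi_n(\lambda)=E\Big\{\sqrt{u_n^2+\lambda^2\Delta_n^2}-u_n\Big\}=E\bigg\{\frac{\lambda^2\Delta_n^2}{\sqrt{u_n^2+\lambda^2\Delta_n^2}+u_n}\bigg\}.$$

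Apply Lemma 3.3 to $F=(u_n,\lambda\Delta_n)$, for which $TF=(u_{n+1},\lambda\Delta_{n+1})$. Its left side is $E\{\lambda\Delta_n^2/|F|\}\ge\psi_n(\lambda)/\lambda$. Hence

$$\psi_n(\lambda)/\lambda\le2\ell\big(\psi_n(\lambda)-\psi_{n+1}(\lambda)\big)+7\ell e_n.$$

Take $\lambda_n=(n+1)/\kappa$ and $d_n=\psi_n(\lambda_n)$. The function $\psi_{n+1}(\lambda)/\lambda^2$ is nonincreasing, so

$$\psi_{n+1}(\lambda_n)\ge\Big(\frac{n+1}{n+2}\Big)^2d_{n+1}\ge\Big(1-\frac2{n+2}\Big)d_{n+1}.$$

Substituting and dividing by $\ell$,

$$11\,\frac{d_n}{n+1}\le2(d_n-d_{n+1})+4\,\frac{d_{n+1}}{n+2}+7e_n.$$

Sum over $n<N$ and write $\Sigma=\sum_{n<N}d_n/(n+1)$. The result is

$$11\Sigma\le4\Sigma-2d_0-\Big(2-\frac4{N+1}\Big)d_N+7\sum_{n<N}e_n,$$

whence $\Sigma\le\sum_{n<N}e_n$. Thus (6) and (7) hold with

$$W_n=\sqrt{u_n^2+\lambda_n^2\Delta_n^2}-u_n,\qquad b_n=W_n/(n+1).$$

Inequality (8) follows from (6) and the identity

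$$M_nf-T^nf=\frac1{n+1}\sum_{m<n}(m+1)\Delta_m.\tag{9}$$

By (7), $\sum_nb_n<\infty$ a.s. Kronecker's lemma shows that the Cesàro means of $W_n$ tend to $0$ a.s., and by concavity so do those of $\sqrt{W_n}$. Also,

$$\lambda_n|\Delta_n|=\sqrt{W_n^2+2u_nW_n}\le W_n+\sqrt{2\|u_0\|_\infty W_n}.$$

So (9) tends to $0$ a.s., which proves (1). $\square$

Put $c=3(1+\kappa)$ and $r(f,y)=(f^*-cy)^+$. By definition, $T^nf\le cy+r(f,y)$ for all $n$.

LEMMA 3.5. *If $f\ge0$ is bounded and $y>0$, then $Er(f,y)\le c\,E\{f\log(1+f/y)\}$.*

PROOF. Applying (4) to $fI_{\{f>t/2\}}$ gives $P(Mf>t)\le(2/t)E\{fI_{\{f>t/2\}}\}$. Integration over $t>2y$ yields $E(Mf-2y)^+\le2E\{f\log^+(f/y)\}$. By (8),

$$r(f,y)\le(1+\kappa)(Mf-2y)^++\kappa\sum_mb_m.$$

Now take expectations and use (7). $\square$

Taking $y=1$ and using monotone convergence proves (3).

3.3. *From $L\log L$ to $L\log\log L$.* In this subsection $f_n=T^nf$, and the index $N$ always runs over $1,2,4,8,\dots$. We first show that the orbit of a bounded function changes little over short stretches of time.

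LEMMA 3.6. *Suppose $0\le f\le L$ and $0<y\le L$. Let $H=\log(1+2L/y)$ and $R\ge2H^2$. There is $G\ge0$ with $EG\le C\,Ef$ such that*

$$|f_m-f_n|\le Cy+G\qquad\text{whenever }n\le m\le n+n/R.$$

PROOF. Note that $H>1$. With $\Delta_n=f_n-f_{n+1}$, define

$$v_N=\sum_{n=N}^{2N-1}T^{2N-n}|\Delta_n|,\qquad\eta_N(z)=\sum_{n=N}^{2N-1}T^{2N-n}b_n(f,z)\quad(z>0).$$

Using (6) once with $y$ and once with $L$,

$$v_N\le\kappa\big(f_{2N}+y+\eta_N(y)\big)\qquad\text{and}\qquad v_N\le\kappa\big(2L+\eta_N(L)\big).$$

Therefore, with $\gamma_N=\min\{\eta_N(y),2L\}$,

$$v_N\le\kappa\big(f_{2N}+y+\gamma_N+\eta_N(L)\big).\tag{10}$$

By (7), $\sum_NE\gamma_N\le J_y(f)\le H\,Ef$ and $\sum_NE\eta_N(L)\le J_L(f)\le Ef$. Put

$$G_1=r(f,y)+\sum_Nr(\gamma_N,y),\qquad G_2=\sum_N\frac1N\sum_{j=2N}^{4N-1}T^{j-2N}\eta_N(L).$$

Since $f$ and $\gamma_N$ are at most $2L$, Lemma 3.5 gives $EG_1\le2cH^2Ef$. Also, $EG_2\le2Ef$.

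Let $2N\le j<4N$. For each of the $N$ indices $n\in[N,2N)$ we have $\Delta_j=T^{j-n}\Delta_n$. Hence, by (10),

$$|\Delta_j|\le\frac1NT^{j-2N}v_N\le\frac{4\kappa}j\big((2c+1)y+G_1\big)+\frac\kappa NT^{j-2N}\eta_N(L).$$

If $n<m\le n+n/R$, then $n\ge R>2$, and we may sum this bound over $n\le j<m$. We get

$$|f_m-f_n|\le\frac{4\kappa}R\big((2c+1)y+G_1\big)+\kappa G_2.$$

Since $R\ge2H^2$, the choice $G=4\kappa G_1/R+\kappa G_2$ works. $\square$

The next lemma is the central estimate. Its main term $M_nf$ is linear in $f$ and its error is controlled in $L_1$. For this reason it can be summed over the levels of an unbounded function without loss.

LEMMA 3.7. *Suppose $0\le f\le L$ and $0<y\le1\le L$, and let $H=\log(1+2L/y)$. There is $G\ge0$ with $EG\le C\log(2H/y)\,Ef$ such that*

$$\min\{f_n,1\}\le C_0(M_nf+y)+G\qquad\text{for all }n,$$

*where $C_0\ge2$ depends only on $\ell$.*

PROOF. Let $R$ be the power of $2$ with $2H^2\le R<4H^2$. Let $\Gamma$ be the set of positive integers whose intersection with each $[N,2N)$ consists of the multiples of $\max\{1,N/R\}$ in that interval. This intersection contains $N$ and has at most $R$ points.

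Put $w_n=\min\{f_n,1\}$ and $a_n=Ew_n$. Since $T^jw_n$ is bounded both by $f_{n+j}$ and by $1$,

$$T^jw_n\le w_{n+j}.\tag{11}$$

In particular, $a_n$ is nondecreasing, and $a_n\le Ef$. For $s\in\Gamma\setminus\{1\}$, with predecessor $s'$ in $\Gamma$, define $g_s=w_s-T^{s-s'}w_{s'}$. Then $0\le g_s\le1$ and $\sum_sEg_s=\sum_s(a_s-a_{s'})\le Ef$. For $t\in\Gamma\cap[2N,4N)$, telescoping gives

$$w_t=T^{t-N}w_N+\sum_{s\in\Gamma,\ N<s\le t}T^{t-s}g_s.\tag{12}$$

The sum in (12) has at most $2R$ terms, and $T^{t-s}g_s\le cy/R+r(g_s,y/R)$. So this sum is at most $2cy+G_3$, where $G_3=\sum_{s\in\Gamma\setminus\{1\}}r(g_s,y/R)$. By Lemma 3.5,

$$EG_3\le c\log(1+R/y)\,Ef.$$

To bound the first term of (12), observe that

$$M_{t-N}w_N\le\frac1{t-N+1}\sum_{j=N}^tf_j\le2M_tf.$$

Since $t-N<3N$, inequality (8) applied to $w_N$ yields

$$T^{t-N}w_N\le(1+\kappa)(2M_tf+y)+\kappa B_N,\qquad B_N=\sum_{m<3N}b_m(w_N,y).$$

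Let $h=\log(1+1/y)$. The function $x\mapsto\int_0^x\log(1+s/y)\,ds$ is $h$-Lipschitz on $[0,1]$. So (7) and (11) give

$$EB_N\le J_y(w_N)-J_y(T^{3N}w_N)\le J_y(w_N)-J_y(w_{4N})+h(a_{4N}-a_N).$$

The right side telescopes over $N$. Thus $G_4=\sum_NB_N$ satisfies

$$EG_4\le J_y(w_1)+J_y(w_2)+2h\,Ef\le4h\,Ef.$$

We have shown that $w_t\le C(M_tf+y)+G_3+\kappa G_4$ for all $t\in\Gamma$ with $t\ge2$.

Given $n\ge2$, let $t$ be the largest point of $\Gamma$ not exceeding $n$. Then $2\le t\le n\le t+t/R$. Hence $M_tf\le2M_nf$, and $w_n\le w_t+|f_n-f_t|$, where the last term is controlled by Lemma 3.6. For $n\le1$ one simply has $w_n\le2M_nf$. Finally, $1$, $h$ and $\log(1+R/y)$ are all at most $C\log(2H/y)$. $\square$

PROOF OF THEOREM 3.1. It remains to prove (2) and (1). Let $f\ge0$ be integrable. For $q\ge1$, apply Lemma 3.7 to

$$f^{(q)}=fI_{\{e^q<f\le e^{q+1}\}},\qquad L=e^{q+1},\qquad y=\frac1{4C_0q^2}.$$

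Here $H\le Cq$, so the resulting variable $G^{(q)}$ satisfies

$$EG^{(q)}\le C\log(q+1)\,Ef^{(q)}\le C\,E\Lambda(f^{(q)}).$$

Let $g=\sum_qf^{(q)}$ and $G=\sum_qG^{(q)}$. Then $EG\le C\,E\Lambda(f)$. Since $x\mapsto\min\{x,1\}$ is subadditive on $[0,\infty)$ and $\sum_qq^{-2}<2$,

$$\min\{T^ng,1\}\le C_0Mf+\tfrac12+G\qquad\text{for all }n.$$

Now $f\le g+e$. Hence $f^*>4$ forces $T^ng>1$ for some $n$, and therefore $C_0Mf+G\ge\frac12$. By (4) and Markov's inequality, $P(f^*>4)\le C\,E\Lambda(f)$. Replacing $f$ with $4|f|/\lambda$ proves (2).

Finally, let $f\in L\log\log L$ and $h_a=|f|I_{\{|f|>a\}}$. By Lemma 3.4, relation (1) holds for bounded functions. Therefore

$$\limsup_n|T^nf-E(f\mid\mathcal D)|\le h_a^*+E(h_a\mid\mathcal D).$$

As $a\to\infty$, the right side tends to $0$ in probability, by (2) and dominated convergence. $\square$

3.4. *Examples.* Theorem 3.2 rests on a chain in which mass, stored on sets of very small probability, is released around a circle at constant speed.

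EXAMPLE 3.8. Fix an integer $R\ge7$. Let $\delta=1/(4R)$ and $\mathcal X=(\mathbb R/\mathbb Z)\times\{0,1,\dots,2R\}$. Define a kernel $Q$ by the following moves from $(z,d)$.

- With probability $\delta$, go to $(z,\min\{d+1,2R\})$.
- With probability $1-\delta$, go to $(z,d-1)$ if $d\ge1$, and to $(z+\xi,0)$ if $d=0$. Here $\xi$ is a centered Cauchy variable of scale $1/R$.

Let $\tau$ be the product of Lebesgue measure and the probability vector $\tau_d=\tau_0(4R-1)^{-d}$. Then $Q$ is $\tau$-reversible and $\tau_0\ge1-(4R-1)^{-1}$.

After $2R+1$ moves of the second kind, the chain is at level $0$, and its position has a density bounded below by a positive constant. So Doeblin's condition holds, and $Q^nh\to\int h\,d\tau$ uniformly for bounded $h$.

For $0\le j<R$, let $U_j=[j/R,(j+1)/R)$. Define $f=1/\tau_{2j}$ on $U_j\times\{2j\}$, and $f=0$ off these sets. We claim that

$$\int f\,d\tau=1,\qquad f\le e^{R^2},\qquad\tau\Big(\sup_nQ^{2n}f\ge\frac{\log R}{32}\Big)\ge1-\frac2{\sqrt R}.\tag{13}$$

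The first assertion is clear, and the second follows from $f\le(4R)^{2R}$ and $R\ge7$.

For the third, note that by reversibility $Q^nf$ is the $\tau$-density at time $n$ of the chain started with density $f$. Fix $0\le i<R$ and take $n=2(i+1)$. With probability at least $1-n\delta\ge\frac12$, the first $n$ moves are all of the second kind. This event is independent of the starting point and of the Cauchy variables.

On this event, a chain started in $U_j\times\{2j\}$ with $j\le i$ descends to level $0$ and then makes $2m$ Cauchy steps, where $m=i-j+1$. Their sum is Cauchy of scale $t=2m/R$. Its density on $[-t/2,t/2]$ is at least $4/(5\pi t)\ge R/(8m)$, and points of $U_j$ and $U_i$ differ by less than $t/2$. Each $U_j\times\{2j\}$ has initial mass $1/R$. Consequently, a.e. on $U_i\times\{0\}$,

$$Q^{2(i+1)}f\ge\frac12\sum_{m=1}^{i+1}\frac1R\cdot\frac R{8m}\ge\frac{\log(i+1)}{16}.$$

Thus $\sup_nQ^{2n}f\ge(\log R)/32$ a.e. on $[R^{-1/2},1)\times\{0\}$, and (13) follows.

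PROOF OF THEOREM 3.2. Choose $t_j\to\infty$ with $\Phi(t_j)\le2^{-j}t_j\log\log t_j$, and put

$$R_j=\big\lfloor\sqrt{\log t_j}\big\rfloor,\qquad c_j=j/\log R_j.$$

We take $t_j$ so large that $R_j\ge7$ and $c_j\le2^{-j}$. Then $\log\log t_j\le3\log R_j$.

Let $\mathcal X_j,\tau^{(j)},Q_j,f^{(j)}$ be given by Example 3.8 with $R=R_j$. Let $\mathcal X,\tau,Q$ be the products over $j$ of the spaces, measures and kernels, and set $P(dx,dy)=\tau(dx)Q(x,dy)$. The kernel $Q$ is $\tau$-reversible, so $T^n(h(X))=Q^{2n}h(X)$.

If $h$ is a finite product of bounded functions of single coordinates, then $Q^nh\to\int h\,d\tau$ uniformly. By density, convergence holds in $L_2(\tau)$ for all $h\in L_2(\tau)$. The indicator of an event in $\overline{\sigma(X)}\cap\overline{\sigma(Y)}$ is a.s. of the form $h(X)$ and is fixed by $T$. Hence it is a.s. constant, and the intersection is $\mathcal N$.

Define $f(x)=\sup_jc_jf^{(j)}(x_j)$. Then $\int f\,d\tau\le\sum_jc_j\le1$. Since $\Phi(t)/t$ is nondecreasing and $c_jf^{(j)}\le t_j$,

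$$\int\Phi(f)\,d\tau\le\sum_j\int\Phi(c_jf^{(j)})\,d\tau^{(j)}\le\sum_jc_j\frac{\Phi(t_j)}{t_j}\le3\sum_jj2^{-j}<\infty.$$

By (13), $\sup_nQ^{2n}f\ge j/32$ with probability at least $1-2R_j^{-1/2}$, for every $j$. So $\sup_nQ^{2n}f=\infty$ a.s. As each $Q^{2n}f$ is a.s. finite, the upper limit is a.s. infinite. $\square$

**4. $k$-component Gibbs sampler.** Now let $(\Omega,\mathcal F)$ be a product of $k\ge2$ measurable spaces, and let $\mathcal A_i$ be generated by all coordinates except the $i$th. Assume that each coordinate has a regular conditional distribution given the others. Let $K_i$ be the kernel that redraws the $i$th coordinate from this distribution, so that $K_i\phi$ is a version of $E_i\phi$.

A *Gibbs kernel* $K$ is obtained from a scan operator $T$ by replacing each $E_i$ with $K_i$. Examples are the systematic scan $K_1\cdots K_k$, the random scan $k^{-1}\sum_iK_i$, and the scan along a fresh random permutation. Let $(\omega_n)$ be the chain with kernel $K$ and $\omega_0\sim P$.

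THEOREM 4.1. *For every $P$ and every Gibbs kernel $K$, the following are equivalent.*

(a) $\mathcal D=\mathcal N$.

(b) $\frac1n\sum_{j<n}\phi(\omega_j)\to\int\phi\,dP$ *a.s., for each $\phi\in L_1(P)$.*

(c) *For each $\phi\in L\log\log L$, one has $K^n\phi(\omega)\to\int\phi\,dP$ for $P$-almost all $\omega$.*

(d) *For each probability $\nu\ll P$ with $d\nu/dP\in L\log\log L$, one has $d(\nu K^n)/dP\to1$ a.s.*

*Already for $k=2$, the class $L\log\log L$ cannot be replaced by a larger Orlicz class in* (c) *or in* (d).

For two components and the systematic scan, the equivalence of (a) and (b) is Theorem 4.2 of [2].

PROOF. The function $K^n\phi$ is a version of $T^n\phi$. If $h=d\nu/dP$, then $\nu K^n$ has density $\widetilde T^nh$, where $\widetilde T$ is the scan operator obtained by reversing each product in $T$. By Theorem 3.1, (a) implies (c) and (d).

Assume (c). Let $U$ be a bounded measurable function of $\omega_0,\dots,\omega_j$, and $V$ a bounded measurable function of the whole path. Let $v(\omega)$ be the mean of $V$ for the chain started at $\omega$. With $\theta$ denoting the shift, the Markov property gives

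$$E\{U\cdot V\circ\theta^{j+n}\}=E\{U\cdot K^nv(\omega_j)\}\to EU\cdot EV.$$

So the stationary chain is mixing, and (b) follows from Birkhoff's theorem.

Conversely, let $F\in\mathcal D$ with $P(F)>0$. Then $TI_F=\widetilde TI_F=I_F$, and hence $I_F(\omega_n)=I_F(\omega_0)$ a.s. Each of (b), (c) and (d), applied to $\phi=I_F$ or to $\nu=P(\cdot\mid F)$, forces $P(F)=1$.

For optimality, take $P$, $Q$ and $f$ from the proof of Theorem 3.2, and let $K$ redraw first $Y$ and then $X$. Then (a) holds, but (c) fails for $\phi=f(X)$. Since $\widetilde T^n(f(Y))=Q^{2n}f(Y)$, condition (d) fails for the density proportional to $f(Y)$. $\square$

In general, the exceptional set in (c) must depend on $\phi$.

EXAMPLE 4.2. Let $X=(X_j)$ and $Y=(Y_j)$, where the pairs $(X_j,Y_j)$ are independent standard bivariate normal with correlation $\frac12$. The product argument in the proof of Theorem 3.2, with $L_2$ convergence in each factor, gives $\mathcal D=\mathcal N$.

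After $n\ge1$ sweeps from any fixed point, the $X_j$ are independent normal with variance $1-16^{-n}$. By Kakutani's theorem, $K^n(\omega,\cdot)$ is singular with respect to $P$ for all $\omega$ and $n\ge1$. So each $\omega$ admits a $P$-null set $F$ with $K^n(\omega,F)=1$ for all $n\ge1$. In particular, convergence in total variation fails from every starting point.

When $P$ is dominated, total variation convergence does hold, and it does not depend on the order of the updates. Call a sequence $i_1,i_2,\dots$ in $\{1,\dots,k\}$ *complete* if it takes each value infinitely often. No bound on the gaps is required. Write $K^{(n)}=K_{i_1}\cdots K_{i_n}$, and let $\|\cdot\|$ be the total variation norm.

THEOREM 4.3. *Suppose $P\ll\mu_1\times\cdots\times\mu_k$, where the $\mu_i$ are $\sigma$-finite.*

(i) *If $\mathcal D=\mathcal N$ and $(i_n)$ is complete, then $\|\nu K^{(n)}-P\|\to0$ for every probability $\nu$ such that $\nu K^{(m)}\ll P$ for some $m$.*

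(ii) *If $\mathcal F$ is countably generated, then $\mathcal D=\mathcal N$ if and only if there is $S\in\mathcal F$ with $P(S)=1$ such that $\|K^{(n)}(\omega,\cdot)-P\|\to0$ for all $\omega\in S$ and all complete sequences.*

PROOF. We may assume that the $\mu_i$ are probabilities. Let $p$ be a density of $P$. Let $K_i'$ redraw the $i$th coordinate from the normalized section of $p$, or from $\mu_i$ if that section cannot be normalized. Then $K_i'$ also represents $E_i$.

For nonempty $J\subset\{1,\dots,k\}$, put $\mu_J=\prod_{i\in J}\mu_i$ and $E_J=E(\cdot\mid\bigcap_{i\in J}\overline{\mathcal A_i})$. Let $E_\varnothing$ be the identity. In the first two steps, $(h_n)$ is any sequence of measurable functions with $|h_n|\le1$.

*Step 1. If $\|h_n-E_ih_n\|_2\to0$ for all $i\in J$, then $\|h_n-E_Jh_n\|_2\to0$.*

Let $T_J$ be the product of the $E_i$, $i\in J$, each taken once. Using the kernels $K_i'$, we can write

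$$T_Jh(\omega)=\int\rho(\omega,t)\,h(t,\omega_{J^c})\,\mu_J(dt),$$

where $\rho\in L_1(P\times\mu_J)$ is a product of conditional densities. Approximate $\rho$ within $\varepsilon$ in $L_1(P\times\mu_J)$ by a finite sum $\sum_q\alpha_q(\omega)\beta_q(t)$ with bounded $\alpha_q,\beta_q$.

For $|h|\le1$, the function $T_Jh$ is then within $\varepsilon$ in $L_1(P)$ of $\sum_q\alpha_q\gamma_q$, where

$$\gamma_q(\omega)=\int\beta_q(t)\,h(t,\omega_{J^c})\,\mu_J(dt).$$

Since $\gamma_q$ depends only on $\omega_{J^c}$, multiplication by $\gamma_q$ commutes with $T_J$ and with $E_J$. As $E_JT_J=E_J$, it follows that

$$\sup_{|h|\le1}\|T_J^{m+1}h-E_Jh\|_1\le2\varepsilon+\sum_q\|\beta_q\|_\infty\|T_J^m\alpha_q-E_J\alpha_q\|_1.$$

The sum tends to $0$ as $m\to\infty$ by Theorem 3.1. Since $\varepsilon$ is arbitrary, so does the supremum. For fixed $m$, the assumption gives $\|h_n-T_J^mh_n\|_1\to0$. Hence $h_n-E_Jh_n\to0$ in $L_1$, and by boundedness also in $L_2$.

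*Step 2. Let $V_n$ be finite products whose set of indices is exactly $J$. If $\|h_n\|_2-\|V_nh_n\|_2\to0$, then $\|h_n-E_Jh_n\|_2\to0$.*

We argue by induction on the size of $J$, the empty case being trivial. Reading the factors in the order in which they act, let $j$ be the last index to make its first appearance. After splitting into finitely many subsequences, we may assume that $j$ does not depend on $n$. Thus $V_n=V_n''E_jV_n'$, where the set of indices of $V_n'$ is $J'=J\setminus\{j\}$, and

$$\|h_n\|_2\ge\|V_n'h_n\|_2\ge\|E_jV_n'h_n\|_2\ge\|V_nh_n\|_2.$$

By induction, $h_n-E_{J'}h_n\to0$ in $L_2$. Hence $h_n-E_ih_n\to0$ for $i\in J'$, and $h_n-V_n'h_n\to0$. Also,

$$\|V_n'h_n-E_jV_n'h_n\|_2^2=\|V_n'h_n\|_2^2-\|E_jV_n'h_n\|_2^2\to0.$$

So $h_n-E_jh_n\to0$ as well, and Step 1 applies.

*Step 3. Proof of* (i). Let $|h|\le1$ and $h_n=E_{i_n}\cdots E_{i_1}h$. The norms $\|h_n\|_2$ decrease to a limit. Choose $n'>n$ such that $i_{n+1},\dots,i_{n'}$ include all indices, and take $V_n=E_{i_{n'}}\cdots E_{i_{n+1}}$. Step 2 and $\mathcal D=\mathcal N$ give $h_n\to Eh$ in $L_2$. By approximation, $h_n\to Eh$ in $L_1$ for every integrable $h$. Apply this to the density of $\nu K^{(m)}$ and to the sequence $(i_n)_{n>m}$.

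*Step 4. Proof of* (ii). Let $W$ be a finite product of the $K_i$ containing every index, and let $W'$ be the corresponding product of the $K_i'$. Each $K_i'$ is absolutely continuous with respect to the kernel that redraws the $i$th coordinate from $\mu_i$. This relation is preserved under composition, so $W'(\omega,\cdot)\ll\mu_1\times\cdots\times\mu_k$ for all $\omega$.

By countable generation, $W(\omega,\cdot)=W'(\omega,\cdot)$ for almost all $\omega$. By stationarity, $W(\omega,\{p=0\})=0$ for almost all $\omega$. Hence $W(\omega,\cdot)\ll P$ for almost all $\omega$. There are only countably many $W$, so a single set $S$ with $P(S)=1$ serves for all of them. If $\mathcal D=\mathcal N$, part (i) applies to $\nu=\delta_\omega$ for each $\omega\in S$.

Conversely, if $F\in\mathcal D$, then $K^{(n)}(\cdot,F)=I_F$ a.s. for all $n$. Convergence on $S$ gives $I_F=P(F)$ a.s., so $F\in\mathcal N$. $\square$

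REMARK 4.4 (Nonperiodic orders). For $k=2$, part (i) gives convergence from every $\omega$ with $K(\omega,\cdot)\ll P$, as in Theorem 4.5 of [2]. The new content of Theorem 4.3 is for $k\ge3$, where it has no counterpart for arbitrary $\sigma$-fields. Indeed, Lan, Hu and Sun [11] construct three $\sigma$-fields and a nonperiodic order along which iterated conditional expectations fail to converge in probability. They prove convergence for all orders when $P$ is purely atomic. Their counterexample also shows that periodicity cannot simply be dropped from Corollary 2.1.
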